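# MV-monoids, MTL and uninorm logic are coNEXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of the basic varieties built from totally ordered commutative monoids. For MV-monoids, commutative distributive ℓ-monoids, semilinear commutative residuated lattices, and the algebras of the fuzzy logics MTL, IMTL, UL and IUL, the equational and universal theories are coNEXPTIME-complete. In particular, uninorm logic UL and its involutive extension IUL are decidable, and MTL is not in coNP.

## 1. Introduction

A *tomonoid* is a commutative monoid with a total order that is preserved by multiplication. Commutative distributive ℓ-monoids are the subdirect products of tomonoids [13]. MV-monoids are the unit intervals of the unital ones [1]. Abbadini, Aglianò and Fioravanti [2] studied small varieties of MV-monoids, motivated by their link with many-valued logic. We ask how hard it is to recognize the laws of the whole variety, and of the many-valued logics obtained by adding an implication to tomonoids.

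An *FLe-algebra* $(A,\wedge,\vee,\cdot,\to,e,f)$ is a lattice with a commutative monoid structure $(\cdot,e)$ and a constant $f$, such that $xy\le z\iff y\le x\to z$. It is *semilinear* if it is a subdirect product of chains, and *involutive* if $(x\to f)\to f=x$.

UL-algebras are semilinear FLe-algebras with bounds $\bot,\top$, and IUL-algebras are the involutive ones [14]. Adding $e=\top$ and $f=\bot$ gives MTL-algebras and IMTL-algebras [8]. Theoremhood and finite consequence in these logics correspond to equations and quasi-equations of the varieties. MTL is the logic of all left-continuous t-norms [11], and UL is the logic of all residuated uninorms [14].

### Previous results

- Łukasiewicz logic [15] and the logic of continuous t-norms [3] are coNP-complete.
- Commutative distributive ℓ-monoids lack the finite model property, and the decidability of their equations was left open in [6]. Draisma, Metcalfe and Santschi [7] recently proved their universal theory decidable. Together with [1, 2], this gives decidability for MV-monoids. Their theorem gives no complexity bound and does not include implication.
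- The complexity of MTL is a long-standing problem [10]. A hyper-Ackermannian upper bound was obtained in [5] and improved to Ackermannian in [4]. The best lower bound I know of is coNP-hardness.
- To my knowledge, the decidability of UL and IUL has been open since their introduction [14].

### New results

**Theorem 1.** *For each of the following varieties, the equational, quasi-equational and universal theories are coNEXPTIME-complete:*

1. *MV-monoids;*
2. *commutative distributive ℓ-monoids;*
3. *semilinear FLe-algebras;*
4. *UL-algebras, IUL-algebras, MTL-algebras and IMTL-algebras.*

Thus theoremhood and finite consequence in all four logics are decidable. By the nondeterministic time hierarchy theorem, none of these problems is in coNP. The lower bound holds in the following stronger form, which also applies to every logic between UL and IMTL.

**Theorem 2.** *For every language in NEXPTIME there is a polynomial-time map from words to inequalities of the form "meet of monomials $\le$ join of monomials" with the following property. If the word is in the language, the inequality fails in a finite IMTL-chain. Otherwise it holds in every tomonoid.*

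Both proofs use two-colourings of $\mathbb N^n$ that are monotone in every direction. We show that the colours are convexly separated on each residue class modulo some $q\le 2n$. This reduces the relevant data to exponentially many parameters. We then bound those parameters by $n$ rounds of linear programming.

Throughout, $\delta_i$ denotes a unit vector and $\|\cdot\|$ is the maximum norm.

## 2. Coherent colourings

Let $I$ be a finite set of *sorts*. A *point* is an element of $I\times\mathbb N^n$. We usually suppress the sort, which is unchanged by adding a vector. A *colouring* $\sigma$ assigns $+1$ or $-1$ to every point, making it *positive* or *negative*.

A vector $v\in\mathbb Z^n$ is *ascending* if $\sigma(x)\le\sigma(x+v)$ whenever $x$ and $x+v$ are points. It is *descending* if $-v$ is ascending. The colouring is **coherent** if every vector is ascending or descending. The ascending vectors in $\mathbb N^n$ are closed under addition, and so are the descending ones.

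The same definitions apply to a colouring of any subset of $\mathbb Z^n$. With one sort, coherence says that there are no negative $a,a'$ and positive $b,b'$ with $a+a'=b+b'$. In threshold logic this condition is called 2-asummability.

Let $x_1,\dots,x_n$ and $t_i$ ($i\in I$) be elements of a tomonoid, and write $x^w=\prod x_j^{w_j}$. The *induced colouring* makes $(i,w)$ negative exactly when $x^w\le t_i$. It is coherent: split $v=v^+-v^-$ into its positive and negative parts, and compare $x^{v^+}$ with $x^{v^-}$.

For the converse we use Girard's phase semantics; see [9]. Let $D_i\subseteq\mathbb N^n$ be the negative set of sort $i$, and put $X-w=\{u\in\mathbb N^n:u+w\in X\}$. Call a set *closed* if it is an intersection of sets $D_i-w$, the empty intersection being $\mathbb N^n$. Write $\mathrm{cl}$ for closure and $[w]=\mathrm{cl}\{w\}$.

**Lemma 3.** *If $\sigma$ is coherent, the closed sets form a bounded FLe-chain $\mathbf A(\sigma)$ under inclusion, with any closed set as $f$ and with*

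$$X\cdot Y=\mathrm{cl}(X+Y),\qquad X\to Y=\bigcap_{w\in X}(Y-w),\qquad e=[0].$$

*We have $[u][w]=[u+w]$ and $[w]\to Y=Y-w$. If every $D_i$ has the form $f-w$, then $\mathbf A(\sigma)$ is involutive.*

*Proof.* For closed $Y$ and arbitrary $X$, the set $X\to Y$ is closed. Hence $X+Z\subseteq Y$ implies $\mathrm{cl}X+\mathrm{cl}Z\subseteq Y$. This gives the monoid laws, residuation and the two formulas.

Suppose $D_i-w$ and $D_j-w'$ were incomparable. Take $u$ in only the first and $u'$ in only the second. Then $u'-u$ is neither ascending nor descending. So these sets form a chain, and so do their intersections.

Under the last hypothesis every closed set has the form $X\to f$, and $((X\to f)\to f)\to f=X\to f$. ∎

## 3. Separation on residue classes

Let $q$ be the least power of two with $q\ge n+1$.

**Lemma 4.** *In a coherent colouring, the positive and negative points of one sort and one residue class modulo $q$ have disjoint convex hulls.*

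*Proof.* If two points have the same colour and an integer midpoint, the midpoint has that colour, because the colouring is monotone along half their difference. By repeated pairing, the average of $q$ points of one colour that are congruent modulo $q$ has that colour too.

Suppose the hulls meet. Apply Carathéodory's theorem to the differences of positive and negative points, repeating points if necessary. We obtain negative $a_1,\dots,a_q$ and positive $b_1,\dots,b_q$ in the class, and positive integers $\gamma_t$, such that

$$\sum_t\gamma_tv_t=0,\qquad\text{where } v_t=(b_t-a_t)/q\in\mathbb Z^n.$$

Since $q$ steps of $v_t$ lead from $a_t$ to $b_t$, the vector $v_t$ is not descending. So it is ascending. The average $\bar a$ of the $a_t$ is negative, and the average $\bar b$ of the $b_t$ is positive.

Start at $\bar b$ and let $\tau$ increase through $(0,1)$. Whenever $\tau\gamma_t$ is an integer, take a step $v_t$, performing simultaneous steps one at a time. If $m_t$ steps $v_t$ have been taken, then $-1\le m_t-\tau\gamma_t\le0$. The current position is

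$$\bar b+\sum_t m_tv_t=\frac1q\sum_t\bigl(b_t+(m_t-\tau\gamma_t)(b_t-a_t)\bigr).$$

This is a convex combination of the $a_t$ and $b_t$, so the walk stays in $\mathbb N^n$. It ends with $m_t=\gamma_t-1$, at $\bar b-\sum v_t=\bar a$. Thus ascending steps lead from a positive point to a negative one, a contradiction. ∎

Disjoint nonempty convex sets can be properly separated [17, Theorem 11.3]. So every subset $Y$ of such a class that contains both colours has a *separator*: an affine function that is $\ge0$ on the positive points of $Y$, is $\le 0$ on its negative points, and is not identically zero on $Y$.

## 4. Solving systems of constraints

A *constraint* is a list of $r\le4$ triples $(\varepsilon_j,i_j,c_j)\in\{\pm1\}\times I\times\mathbb N^n$, where either $r=1$ or both signs occur. An *instance* of it is a tuple of points $p_j$ of sort $i_j$ with

$$p_j=c_j+w_j,\qquad w_j\in\mathbb N^n,\qquad \sum_j\varepsilon_jw_j=0.$$

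The point $p_j$ is *true* if $\sigma(p_j)=\varepsilon_j$, and *false* otherwise. A colouring satisfies the constraint if every instance has a true point.

A constraint with $r=1$ prescribes the colour of one point. Coherence is expressed by the constraints $(+,i,0),(-,i,0),(+,i',0),(-,i',0)$ for $i,i'\in I$. A *system* is a finite set of constraints that includes these. Let $N$ be its size, so that $n,|I|\le N$ and $\|c_j\|\le2^N$.

**Theorem 5.** *Deciding whether a system has a solution is in NEXPTIME.*

### 4.1. Preliminaries

Let $P=\{z\in\mathbb R^m:Az\ge b\}$, with any finite number of rows and with integer entries bounded by $H\ge2$. The following standard facts hold with a bound $\Delta=H^{\mathrm{poly}(m)}$ [18, §§10.2, 17.1].

**(P1)** The cone $\{Az\ge0\}$ is generated by integer vectors of norm at most $\Delta$. Every point of $P$ is the sum of a point of $P$ of norm at most $\Delta$ and a point of this cone.

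**(P2)** Every integer point of $P$ is $a+2u$, where $a\in P$ is an integer point of norm at most $\Delta$ and $u$ is a nonnegative integer combination of those generators. In particular, $P\cap\mathbb Z^m$ is a finite union of *linear sets* $a+\mathbb Nv_1+\dots+\mathbb Nv_k$ whose data have norm at most $\Delta$.

(P2) follows from (P1) by applying Carathéodory's theorem and rounding the coefficients down to even integers.

A set of points is *$R$-simple* if in each sort it is defined by a Boolean combination, of any length, of linear inequalities whose coefficients and constant terms are integers bounded by $R$.

For a subspace $L\subseteq\mathbb R^n$, an *$L$-slice* is a nonempty set $\{i\}\times((x+L)\cap\mathbb N^n)$. It is *constant* if it has one colour, and *mixed* otherwise. A solution is **$(L,R)$-tame** if:

- **(T1)** $L$ is defined by integer equations with coefficients bounded by $R$;
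- **(T2)** every mixed slice contains a point of norm at most $R$;
- **(T3)** for each colour, the union of the constant slices of that colour is $R$-simple.

Every solution is $(\mathbb R^n,2^N)$-tame. A $(0,R)$-tame solution has $R$-simple colour classes.

### 4.2. Lowering the dimension

**Proposition 6.** *Suppose a system has an $(L,R)$-tame solution $\sigma$, with $L\ne0$ and $R\ge2^N$. Then it has an $(L',R')$-tame solution with $\dim L'<\dim L$ and $R\le R'\le R^{2^{\mathrm{poly}(N)}}$.*

*Proof.* Call a quantity *small* if it is bounded by $R^{2^{p(N)}}$ for a universal polynomial $p$, which we enlarge finitely many times. For small data in at most $2^{\mathrm{poly}(N)}$ unknowns, the bound $\Delta$ is small. Unless stated otherwise, "slice", "mixed" and "constant" refer to $L$ and $\sigma$.

It suffices to find a solution $\sigma'$, a small integer linear form $\ell$ with $\ell|_L\ne0$, and a small number $B$, such that:

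> **(G)** $\sigma'=\sigma$ on the constant slices. On each mixed slice, $\sigma'$ is constant where $\ell>B$ and constant where $\ell<-B$.

To see this, put $L'=L\cap\ker\ell$. An $L'$-slice with $|\ell|\le B$ inside a mixed slice is defined by small equations, so it contains a small point by (P2). On all other $L'$-slices, $\sigma'$ is constant. Each new set in (T3) is a union of the old set, some of these $L'$-slices, and some of the parts $\pm\ell>B$ of mixed slices. So it is $R'$-simple for a small $R'$.

#### Step 1: setting up

Fix a *base point* $s$ of norm at most $R$ in each mixed slice. Let $C=L\cap\mathbb N^n$, and let $F$ be the set of coordinates that do not vanish identically on $C$.

By (P2), a coordinate outside $F$ is small on every mixed slice. If such a coordinate does not vanish on $L$, take it as $\ell$ and put $\sigma'=\sigma$.

We may therefore assume $L\subseteq\mathbb R^F$. By (P1) there is a small $g\in C$ with support $F$. For $m\in\mathbb N$,

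$$v+mg\in C\quad\text{if } v\in L\cap\mathbb Z^n\text{ has all coordinates}\ge-m.\tag{1}$$

In particular, $C$ spans $L$. Reversing all colours and all signs $\varepsilon_j$ if necessary, we are in one of two cases.

- **Case 1.** Every vector in $g+C$ is ascending.
- **Case 2.** The set $g+C$ contains a non-ascending vector and a non-descending vector.

In each case we construct a union $T$ of mixed slices and a real function $\psi$ on points that vanishes outside $T$. Call an instance *live* if it has no true point outside $T$. Divide the slices of $T$ into at most $|I|q^n$ *groups*, according to sort and the residue of the base point modulo $q$. We shall prove the following for a small integer $E$.

**(a)** Every live instance satisfies $\sum_j\varepsilon_j\psi(p_j)\ge-E$.

**(b)** For each group there is an affine function $h$ with $|h(s)-\psi(s)|\le E$ at all its base points.

#### Step 2: the construction in Case 1

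For a mixed slice $S$ with base point $s$, let $k_S$ be the least $k\in\mathbb N$ such that all of $s+kg+C$ is positive. If $y\in S$ is positive, then so is all of $y+g+C$. By (1), $k_S$ therefore exists and $k_S\le\|y\|+1$. Also, $s+kg$ is negative for $0\le k\le k_S-2$.

Let $T$ be the union of the mixed slices with $k_S\ge R+2$, and put $\psi=-k_S$ on each of them.

*Proof of (a).* Let $(p_j)$ be live. If $r=1$, then $p_1=c_1$ is true and so lies in $T$. It cannot be positive, since $\|c_1\|\le R$. So $\varepsilon_1=-1$ and (a) holds.

Let $r\ge2$, and put $k_j=-\psi(p_j)$. Consider the instances of the same constraint whose $j$th point lies in the slice of $p_j$ if that slice is mixed, and otherwise lies in some constant slice of colour $-\varepsilon_j$. By tameness, these instances are defined by a Boolean combination of small inequalities. They include $(p_j)$, so by (P2) they include a small instance $(p_j^0)$. Take a small integer $M\ge 2R+2+\max_j\|p_j^0\|$.

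If $\varepsilon_j=-1$, then every point of $p_j^0+(k_j+M)g+C$ is false. This is clear for a constant slice. For a mixed slice $S$, use $k_S\le k_j+R+1$ and $p_j^0-s+Rg\in C$.

If $\varepsilon_j=+1$, choose a false point $p'_j\ge c_j$ as follows.

- If $p_j\in T$, take $s+(k_j-2)g$. It is $\ge c_j$ because $k_j-2\ge R$ and its coordinates outside $F$ are those of $p_j$.
- If $p_j$ lies in a mixed slice outside $T$, take $p_j$.
- If $p_j$ lies in a constant slice, take $p_j^0$.

In each case (1) gives $p'_j\in p_j^0+(k_j-M)g+C$.

Suppose $\sum\varepsilon_jk_j\ge4M$. Then

$$\sum_{\varepsilon_j=+1}(p'_j-p_j^0)\ \in\ \sum_{\varepsilon_j=-1}(k_j+M)g+C.$$

Some $\varepsilon_j$ equals $-1$, so we can write this vector as $\sum_{\varepsilon_j=-1}(p'_j-p_j^0)$ with $p'_j\in p_j^0+(k_j+M)g+C$. Then $(p'_j)$ is an instance with no true point, a contradiction. This proves (a).

*Proof of (b).* Take a separator $h$ for the union of the rays $s+q\mathbb Ng$, where $s$ runs over the base points of the group. Each ray starts negative and becomes positive. So the slope of $h$ along $g$ is nonnegative. It is nonzero, since otherwise $h$ would vanish on all the rays. Normalize it to $1$. Then $h(s)+qm\le0$ for $0\le qm\le k_S-2$, and $h(s)+qm\ge0$ for $qm\ge k_S$. Hence $|h(s)+k_S|\le q+1$.

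#### Step 3: the construction in Case 2

Let $C^+$ and $C^-$ be the monoids of ascending and descending vectors in $C$, so that $C=C^+\cup C^-$. Choose $v_1,v_2\in g+C$ with $v_1\notin C^+$ and $v_2\notin C^-$.

The real cone generated by $C^+\cup(-C^-)$ does not contain $v_1$. Otherwise $mv_1+b=a$ for some integer $m\ge1$, $a\in C^+$ and $b\in C^-$. Every point $x$ would then satisfy

$$\sigma(x)\ge\sigma(x+v_1)\ge\sigma(x+mv_1+b)=\sigma(x+a)\ge\sigma(x),$$

making $v_1$ ascending.

A proper convex cone lies in a half-space. So there is a nonzero linear form $\lambda$ on $L$ that is $\ge0$ on $C^+$ and $\le0$ on $C^-$. Thus $v\in C$ is ascending if $\lambda(v)>0$, and descending if $\lambda(v)<0$.

Since $\lambda(v_1)\le0\le\lambda(v_2)$, the kernel of $\lambda$ meets the relatively open cone

$$U=\{v\in L:\text{all coordinates of $v$ in $F$ are positive}\}.$$

So the monoid $\lambda(C)$ has elements of both signs. Its closure is a group, because for $a>0>b$ there are positive integers $m,m'$ with $ma+m'b$ arbitrarily close to $0$. Hence $\lambda(C)$ is a cyclic group or is dense.

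In the cyclic case, scale $\lambda$ so that $\lambda(C)=\mathbb Z$. In the dense case, allow *any* positive scaling; no bound below depends on the choice. In both cases:

$$\text{for each } m\in\mathbb N,\ \ \lambda(mg+C)\text{ meets every open interval of length}>1.\tag{2}$$

If $x$ is positive and $y$ is negative in one slice, then $\lambda(y-x)\le1$. Otherwise (1) and (2) give $v\in C$ with $v-(y-x)\in C$ and $0<\lambda(v)<\lambda(y-x)$. The point $x+v$ would be reached from $x$ by an ascending vector and from $y$ by a descending one, which is impossible.

Let $T$ be the union of all mixed slices. On a mixed slice $S$ with base point $s$, put

$$\psi(x)=\lambda(x-s)-\inf\{\lambda(y-s):y\in S\text{ positive}\}.$$

The infimum is finite, and

$$\sigma(x)=\operatorname{sgn}\psi(x)\quad\text{whenever }|\psi(x)|>1.\tag{3}$$

*Proof of (a).* We also show that all points of a live instance $(p_j)$ lie in $T$. For $r=1$, both claims follow from the truth of $p_1$ and from (3).

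Let $r\ge2$. Choose an index $j_0$, with $p_{j_0}\notin T$ if possible, and an index $j_1$ of the opposite sign. For each $j\ne j_0$ choose $u_j\in C$, requiring

$$-3<\varepsilon_j\psi(p_j+u_j)<-1\quad\text{if }p_j\in T.$$

All these points $p_j+u_j$ are false. Define $u_{j_0}$ by $\sum_j\varepsilon_ju_j=0$. By (1) and (2), choosing $u_{j_1}$ last, in $mg+C$ with $m$ large, ensures that $u_{j_0}\in C$.

Now $(p_j+u_j)$ is an instance, so its $j_0$th point is true. Thus $p_{j_0}$ is not a false point of a constant slice. So $p_{j_0}\in T$, and by the choice of $j_0$ all the $p_j$ lie in $T$. Finally, (3) gives

$$\sum_j\varepsilon_j\psi(p_j)=\sum_j\varepsilon_j\psi(p_j+u_j)\ge-10.$$

*Proof of (b).* By (2) and (3), each set $s+qC$ contains a positive point and a negative point with $|\psi|<q+2$. Take a separator $h$ for the union of these sets over the group, and let $h_0$ be its linear part restricted to $L$. We have $h_0\ne0$, since otherwise $h$ would vanish on the union.

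If $v\in C$ and $\lambda(v)\ne0$, the distant points of $s+q\mathbb Nv$ have colour $\operatorname{sgn}\lambda(v)$. So $h_0(v)\lambda(v)\ge0$ on $C$, and by homogeneity and continuity on $U$. Since $\ker\lambda$ meets $U$, the form $h_0$ is a positive multiple of $\lambda$. Normalize so that $h_0=\lambda$. Then $h-\psi$ is constant on each slice of the group, and the two points above give $|h-\psi|\le q+2$.

#### Step 4: recolouring

Let $z$ be a vector of unknowns listing the coefficients of an affine function $h_G$ for each group $G$. In Case 2 it also lists the coefficients of a linear form $\mu$ on $\mathbb R^n$. In Case 1 put $\mu=0$. There are at most $2^{\mathrm{poly}(N)}$ unknowns.

On a slice of $T$ with base point $s$ and group $G$, define

$$\phi_z(x)=\mu(x-s)+h_G(s).$$

Put $\phi_z=0$ outside $T$. For every live instance, impose the inequality $\sum_j\varepsilon_j\phi_z(p_j)\ge0$.

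These inequalities have small integer coefficients. This is clear for the coefficients of the $h_G$. In Case 2, all points of a live instance lie in $T$. So, writing $s_j$ for the base point of the slice of $p_j$, the coefficient vector of $\mu$ is

$$\sum_j\varepsilon_j(p_j-s_j)=\sum_j\varepsilon_j(c_j-s_j),$$

which is small. Hence the inequalities form a finite system $Az\ge0$ with small entries.

Define $\sigma_z$ to be $\operatorname{sgn}\phi_z$ where $\phi_z\ne0$, and $\sigma$ elsewhere. We claim that **if $Az\ge0$, then $\sigma_z$ is a solution.** An instance that is not live keeps its true point. If a live instance had no true point under $\sigma_z$, every $\varepsilon_j\phi_z(p_j)$ would be $\le0$. All of them would then be zero, so the instance would have no true point under $\sigma$ either. This proves the claim.

Let $z^*$ consist of the functions from (b) and, in Case 2, an extension of $\lambda$ to $\mathbb R^n$. Then $|\phi_{z^*}-\psi|\le E$, so $Az^*\ge-5E$ by (a). By (P1),

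$$z^*=z'+z'',\qquad z'\text{ small},\qquad Az''\ge0.$$

In particular, for every base point $s$,

$$\phi_{z''}(s)=0\ \Longrightarrow\ \psi(s)\text{ is small}.\tag{4}$$

#### Step 5: obtaining (G)

*Case 1.* Put $\sigma'=\sigma_{z''}$. The function $\phi_{z''}$ is constant on slices, and the slices where it is nonzero become constant. The remaining mixed slices keep their colouring. By (4) and the definition of $T$, they satisfy $k_S\le K$ for a small $K$.

Let $Y$ be the set of negative points of these remaining slices. Every $x\in Y$ has some coordinate in $F$ below $B_0=R+K\|g\|$, since otherwise $x\in s+k_Sg+C$.

Given $x,y\in Y$, use (P2) to write $x=a+2u$ and $y=a'+2u'$, with $u,u'\in C$ and with $a,a'$ small points of the respective slices. Put $v=u'-u$. Then $x+v=a+u+u'$ and $y-v=a'+u+u'$ are points of those slices. By coherence, one of them is negative. So $Y$ contains a point that is coordinatewise at least $(x+y)/2-B_1$, for a small $B_1$.

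Put $B=2^n(B_0+nB_1)$. Suppose that for each coordinate in $F$, some point of $Y$ exceeded $B$ in that coordinate. Combining these points one at a time would give a point of $Y$ with all coordinates in $F$ above $B_0$, which is impossible. So some coordinate $\ell$ in $F$ is at most $B$ throughout $Y$. This gives (G).

*Case 2.* Suppose first that the cone $\{Az\ge0\}$ contains a vector with $\mu|_L\ne0$. By (P1) it contains a small integer vector $z$ with this property. On each mixed slice, $\phi_z$ equals $\mu$ plus a small constant. So $\sigma'=\sigma_z$ and $\ell=\mu$ satisfy (G).

Otherwise the $\mu$-part of $z''$ vanishes on $L$, so $\lambda$ is the restriction of the small $\mu$-part of $z'$. This bound does not depend on the scaling of $\lambda$, so $\lambda(C)$ cannot be dense. Thus $\lambda$ takes small integer values on a basis of $L$ consisting of small vectors of $C$. By Cramer's rule there are a small integer form $\ell$ and a small positive integer $d$ with $\ell|_L=d\lambda$.

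Put $\sigma'=\sigma_{z''}$. Again $\phi_{z''}$ is constant on slices, and the slices where it is nonzero become constant. On the remaining mixed slices, $\sigma'=\sigma$ and $d\psi-\ell$ is a small constant by (4). So (3) gives (G). ∎

### 4.3. Proof of Theorem 5

Apply Proposition 6 at most $n$ times. A solvable system then has a solution whose colour classes are $R$-simple, with $R\le2^{2^{\mathrm{poly}(N)}}$. We give an exponential-size description of this solution.

Fix a sort and a residue $\rho\in\{0,\dots,q-1\}^n$, and write the points of this class as $\rho+qy$. By (P2), each colour class is, in the coordinates $y$, a finite union of linear sets with doubly exponentially bounded data.

Consider the affine functions that are $\ge0$ on the positive class and $\le0$ on the negative class. They form a polyhedral cone in $\mathbb R^{n+1}$, with one inequality for each offset and each period of these linear sets. The cone contains a function that is not identically zero on the points under consideration: a separator, or a constant if only one colour occurs. Hence one of the integer generators given by (P1) has this property.

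Record that generator and restrict to its zero set. Each linear set either disappears or keeps its offset and a subset of its periods, so the bound on the data persists. The affine dimension drops. After at most $n+1$ repetitions no point remains.

Thus each of the $|I|q^n$ classes has a list of at most $n+1$ integer affine functions, with $2^{\mathrm{poly}(N)}$ bits each. The colour of a point is the sign of the first function that does not vanish there.

The algorithm guesses such lists, treating a point as negative if all the functions vanish. To check a constraint, it runs through all choices of residue and of deciding function (or none) for each of its points. For each choice, the instances with no true point are the solutions of an integer program in at most $4n$ unknowns. Feasibility is decidable in time $n^{O(n)}$ times a polynomial in the length of the program [12]. The total time is $2^{\mathrm{poly}(N)}$. ∎

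## 5. The upper bounds in Theorem 1

**Chains.** We first show that satisfiability of a quantifier-free formula $\varphi$ in the relevant class of chains is in NEXPTIME. For MTL and IMTL, conjoin $e=\top$ and $f=\bot$ to $\varphi$.

List the subterms and constants as $t_1,\dots,t_n$. In the involutive cases, include for each such $t$ a new name $t'$, with the relations $t'=t\to f$ and $t=t'\to f$. Guess a total preorder $\preceq$ on the indices that makes $\varphi$ true and makes each meet and join equivalent to the appropriate argument.

Take $I=\{1,\dots,n\}$, and write $w\vdash i$ for "$(i,w)$ is negative". Require coherence and the following conditions, for all $u,w\in\mathbb N^n$ and all indices.

1. $\delta_i\vdash j$ if and only if $i\preceq j$.
2. If $u\vdash i$ and $w+\delta_i\vdash j$, then $u+w\vdash j$.
3. If $t_k=t_it_j$, then $w+\delta_k\vdash l\iff w+\delta_i+\delta_j\vdash l$.
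4. If $t_k=e$, then $w+\delta_k\vdash l\iff w\vdash l$.
5. If $t_k=t_i\to t_j$, then $w\vdash k\iff w+\delta_i\vdash j$.
6. If $t_k=\top$, then $0\vdash k$, and $w\vdash k$ implies $w+\delta_i\vdash k$.
7. If $t_k=\bot$, then $\delta_k\vdash l$, and $w+\delta_k\vdash l$ implies $w+\delta_k+\delta_i\vdash l$.

This is a system of polynomial size. For example, condition 2 is the constraint $(+,i,0),(+,j,\delta_i),(-,j,0)$. A chain that realizes the guess induces a solution, by taking $x_i$ to be the value of $t_i$ in Section 2.

Conversely, let $\sigma$ be a solution. Conditions 1 and 2 give $[\delta_i]=D_i$, and $D_i\subseteq D_j\iff i\preceq j$. By Lemma 3 and conditions 3–7, the assignment $t_i\mapsto D_i$ respects all listed operations in $\mathbf A(\sigma)$, where $f$ is interpreted by its assigned set. In the involutive cases, condition 5 makes every $D_i$ of the form $f-\delta_j$, so $\mathbf A(\sigma)$ is involutive. Hence $\varphi$ is satisfied in a chain of the required kind, and Theorem 5 gives the bound.

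The same argument, using only conditions 1–4, applies to tomonoids.

**MV-monoids.** Every MV-monoid is a subdirect product of unit intervals $\Gamma(M)$ with $M$ totally ordered ([1] and [2, Corollary 3.2 and Lemma 3.3]). Here $M$ is an additively written tomonoid with an invertible element $1\ge0$ whose integer multiples bound every element. The operations on $\Gamma(M)=[0,1]$ are

$$x\oplus y=(x+y)\wedge1,\qquad x\odot y=(x+y-1)\vee0,$$

and every such interval is an MV-monoid. The boundedness condition can be dropped, by passing to the submonoid of bounded elements. So, using two new variables for $1$ and $-1$, satisfiability in these intervals reduces to satisfiability in tomonoids.

**Varieties.** Each variety in Theorem 1 consists of subdirect products of the chains just treated. To satisfy a quantifier-free formula, guess truth values for its equations that make it true. For each equation guessed false, check that some chain falsifies it while satisfying all the equations guessed true. These checks are necessary by subdirect representation, and sufficient by taking a product. So all the universal theories are in coNEXPTIME.

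## 6. The lower bound

We reduce from Succinct 3SAT, which is NEXPTIME-complete [16, §20.1]. Its input is a circuit that, given the binary index of a clause, outputs the three literals of that clause.

Replace the $i$th clause $l_1\vee l_2\vee l_3$ by the four clauses

$$Y_{i,1}\vee Y_{i,2}\vee Y_{i,3},\qquad \neg Y_{i,t}\vee l_t\quad(t=1,2,3),$$

with new variables $Y_{i,t}$. Give the old variables type $0$, and give $Y_{i,t}$ type $t$. Satisfiability is unchanged. Now each clause has at most one variable of each type, and two different clauses share at most one variable. Name each variable by its type and a *nonzero* bit string of fixed length.

A polynomial-size circuit computes from a clause index $u\in\{0,1\}^k$ bit strings $X_0(u),\dots,X_3(u)$ and vectors $\alpha(u),\beta(u)\in\{0,1\}^4$, as follows. If the clause has a variable of type $t$, then $X_t$ is its name, $\beta_t$ is the value that satisfies its literal, and $\alpha_t=1-\beta_t$. Otherwise $X_t$, $\alpha_t$ and $\beta_t$ are zero.

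### Step 1: variables as directions

Let $\tau(u)$ list the values of all wires of the circuit, including inputs and outputs. Add gates so that it also includes every product $u_iu_j$, even for $i=j$. Let $Z\subseteq\{0,1\}^m$ consist of the points

$$z(u,s)=\bigl(\tau(u),\ s,\ s_0X_0(u),\dots,s_3X_3(u)\bigr),\qquad s_t\in\{\alpha_t(u),\beta_t(u)\}.$$

The set $Z$ is defined by a polynomial-size CNF in its $m$ coordinates. Distinct points of $Z$ differ in at least two coordinates, because $u_i$ is repeated as $u_iu_i$ and names are nonzero.

Call the twelve coordinates $(\alpha,\beta,s)$ of a point of $\{0,1\}^m$ its *pattern*. Define subsets of $\{0,1\}^m$ by

$$Q^-=\{s=\alpha\ne\beta\},\qquad Q^+=\{s=\beta\ne\alpha\}.$$

**Lemma 7.** *The formula is satisfiable if and only if $Z$ has a coherent colouring that is negative on $Z\cap Q^-$ and positive on $Z\cap Q^+$.*

*Proof.* In any clause that contains the variable $(t,X)$, raising $s_t$ from $0$ to $1$ adds the same vector $d_{t,X}$.

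Given a colouring, assign $1$ to the variable if $d_{t,X}$ is ascending, and $0$ otherwise. If clause $u$ were false, changing $s$ from $\alpha(u)$ to $\beta(u)$ one entry at a time would use only descending vectors. But this path leads from a negative point to a positive one. So every clause is true.

Conversely, take a satisfying assignment. In each clause $u$ choose a true literal, of type $t(u)$. Make $z(u,s)$ positive exactly when $s_{t(u)}=\beta_{t(u)}(u)$. This gives the required colours on $Z\cap Q^\pm$.

Suppose $a+a'=b+b'$, with $a,a'$ negative and $b,b'$ positive. The sum $\tau(u)+\tau(u')$ determines $u+u'$ and

$$(u-u')(u-u')^{\mathsf T}=2(uu^{\mathsf T}+u'u'^{\mathsf T})-(u+u')(u+u')^{\mathsf T}.$$

So it determines the unordered pair $\{u,u'\}$; this is the standard quadratic construction of a Sidon set. After renaming, $a,b$ belong to a clause $u$ and $a',b'$ belong to a clause $u'$.

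Put $v=b-a=a'-b'$. Its coordinates $s_{t(u)}$ and $s_{t(u')}$ are nonzero. Whenever the $s_t$-coordinate of $v$ is nonzero, the corresponding name block shows that the two clauses have the same variable of type $t$. Since different clauses share at most one variable, the two chosen variables coincide.

Now $b-a$ moves the corresponding $s$-coordinate towards the assigned value of this variable, while $a'-b'$ moves it away. This is a contradiction. ∎

### Step 2: prescribing only polynomially many colours

In $\{0,1\}^{m+2}$, let

$$\Phi_0=(\{00\}\times Q^+)\cup(\{10\}\times Z)\cup(\{11\}\times Q^-),\qquad \Phi_1=\{0,\delta_1,\dots,\delta_{m+2}\}.$$

Let $\Phi=(\{0\}\times\Phi_0)\cup(\{1\}\times\Phi_1)$. Each piece has a polynomial-size CNF and is selected by initial coordinates, so $\Phi$ has a polynomial-size CNF too. Prescribe the following colours.

- In $\Phi_1$, the point $0$ is negative and the unit vectors are positive.
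- In $\{00\}\times Q^+$, the coordinatewise least point with each pattern is positive.
- In $\{11\}\times Q^-$, the coordinatewise greatest point with each pattern is negative.

**Lemma 8.** *These colours extend to a coherent colouring of $\Phi$ if and only if the formula is satisfiable.*

*Proof.* In a coherent extension, $\Phi_1$ forces all $m+2$ unit vectors to be ascending. So all of $\{00\}\times Q^+$ is positive and all of $\{11\}\times Q^-$ is negative. The middle layer $\{10\}\times Z$ is then coloured as in Lemma 7.

Conversely, colour the two outer layers in this way, and colour the middle layer by Lemma 7. Points of $\Phi_0$ that differ by a unit vector then have the same colour. Suppose $a+a'=b+b'$, with $a,a'$ negative and $b,b'$ positive. The first coordinate leaves three cases, up to renaming.

- All four points lie in $\Phi_1$. This is impossible, since there $a+a'=0\ne b+b'$.
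- The points $a,b$ lie in $\Phi_0$ and $a',b'$ lie in $\Phi_1$. Then $a-b=b'-a'$ is a unit vector, which is impossible.
- All four points lie in $\Phi_0$. The sum of the two layer coordinates is $\ge1$ at negative points and $\le1$ at positive points. So all four lie in the middle layer, contradicting its coherence. ∎

### Step 3: proof of Theorem 2

Form a list of integer affine functions of $y\in\mathbb R^{m+3}$. Include every $y_j$ and every $1-y_j$. For each clause in the CNF of $\Phi$, include its number of true literals minus one. Finally include $d$ minus the sum of all the preceding functions, where the polynomially bounded integer $d$ makes this nonnegative on the cube.

This defines an injective affine map $\iota:\mathbb R^{m+3}\to\mathbb R^n$ with constant coordinate sum $d$, and

$$\iota(\mathbb R^{m+3})\cap\mathbb N^n=\iota(\Phi).$$

The reduction outputs the polynomial-size inequality

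$$\bigwedge_{b\text{ prescribed positive}}x^{\iota(b)}\ \le\ \bigvee_{a\text{ prescribed negative}}x^{\iota(a)}.\tag{5}$$

Suppose (5) fails in a tomonoid. Make $y\in\Phi$ negative exactly when $x^{\iota(y)}$ is at most the right side of (5). By Section 2 this is a coherent extension of the prescribed colours. So the formula is satisfiable.

Conversely, suppose the formula is satisfiable, and transfer the colouring of Lemma 8 to $\iota(\Phi)$. Choose a linear map $W$ whose kernel is the direction space of $\iota(\mathbb R^{m+3})$ and whose first component is $w\mapsto-\sum w_i$. Colour every other $w\in\mathbb N^n$ by the sign of the first nonzero entry of $W(w-\iota(0))$.

The resulting colouring $\sigma$ is coherent. A vector $v$ with $Wv\ne0$ is ascending or descending according to the lexicographic sign of $Wv$. A vector with $Wv=0$ can change colours only within $\iota(\Phi)$, where coherence is known.

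Let $D$ be the negative set, and take $f=D$ in $\mathbf A(\sigma)$. This chain is involutive by Lemma 3. All unit vectors are descending, so $D$ is the least closed set and $[0]=\mathbb N^n$. Thus $f=\bot$ and $e=\top$. The complement of $D$ is finite, so $\mathbf A(\sigma)$ is a finite IMTL-chain.

Put $x_i=[\delta_i]$. Then $x^w=[w]$ equals $\bot$ exactly when $w$ is negative. So the right side of (5) is $\bot$ and the left side is not. ∎

### Completion of the proof of Theorem 1

Every algebra in the listed varieties has a commutative distributive ℓ-monoid reduct, using $\odot$ as the product for MV-monoids. So it satisfies (5) whenever all tomonoids do.

An IMTL-chain $\mathbf A$, or a reduct of it, belongs to each of the varieties in items 2–4. For item 1, form the lexicographic product of $\mathbb Z$ with the tomonoid $A$, with unit $(1,e)$. The map $a\mapsto(1,a)$ embeds $(A,\wedge,\vee,\cdot)$ in the $(\wedge,\vee,\odot)$-reduct of its unit interval.

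Hence, in each listed variety, (5) is valid exactly when the succinct formula is unsatisfiable. All the equational theories are therefore coNEXPTIME-hard. Together with Section 5, this proves Theorem 1. ∎
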